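\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Szeg\H{o}-Weinberger inequality for free elastic bodies]{A Szeg\H{o}-Weinberger inequality for free elastic bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\La(\Om)$ be the first nonzero eigenvalue of the Lam\'e operator in a bounded Lipschitz domain $\Om\subset\R^3$ with traction-free boundary. We prove that $\La(\Om)\le\La(B)$, where $B$ is a ball of the same volume, with equality only for balls. In other words, the ball has the highest fundamental frequency among all free elastic bodies of given volume and material. The result holds for all admissible Lam\'e coefficients and needs no symmetry, convexity, or topological assumption on $\Om$. It extends to the incompressible limit, that is, to the Stokes operator, and for nonnegative Poisson ratios it holds in a quantitative form. The trial fields are extensions of the fundamental modes of the ball. In the main case they cannot be made orthogonal to the rigid motions, and the proof shows that the resulting loss is smaller than the gain from mass transplantation.
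\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In what follows, $B_R$ is the open ball in $\R^3$ of radius $R$ centered at the origin, $r=|x|$, and $\om=x/|x|$. For a vector field $u$, we write $\eps(u)=\frac12(\nabla u+\nabla u^T)$.

Let $\Om\subset\R^3$ be a bounded connected Lipschitz domain, and let the Lam\'e coefficients satisfy the usual assumption:
\begin{enumerate}[label={$\mathbf{(A)}$}]
\item\label{ass} $\mu>0$ and $3\lambda+2\mu>0$. Equivalently, $\mu>0$ and the Poisson ratio $\nu=\frac{\lambda}{2(\lambda+\mu)}$ lies in $(-1,\frac12)$.
\end{enumerate}
Free vibrations of a homogeneous isotropic body of unit density occupying $\Om$ are described by the problem
\begin{equation}\label{eq:EP}
\tag{$\mathcal{EP}$}
\left\{
\begin{aligned}
-\dv\big(2\mu\,\eps(u)+\lambda(\dv u)I\big)&=\La u &&\text{in }\Om,\\
\big(2\mu\,\eps(u)+\lambda(\dv u)I\big)\eta&=0 &&\text{on }\partial\Om,
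\end{aligned}
\right.
\end{equation}
where $\eta$ is the outer normal. By Korn's inequality, the spectrum of \eqref{eq:EP} is discrete. Its kernel is the six-dimensional space of rigid motions $\mathcal R=\{t+\kappa\times x:\ t,\kappa\in\R^3\}$. The square of the fundamental frequency is the first nonzero eigenvalue
\begin{equation}\label{eq:La}
\La(\Om)=\min\left\{\frac{\int_\Om\big(2\mu|\eps(u)|^2+\lambda(\dv u)^2\big)\,dx}{\int_\Om|u|^2\,dx}:\ u\in H^1(\Om;\R^3)\setminus\{0\},\ u\perp\mathcal R\right\},
\end{equation}
orthogonality being understood in $L^2(\Om;\R^3)$. We also consider its incompressible version
\begin{equation}\label{eq:Lainf}
\La^\infty(\Om)=\min\left\{\frac{2\int_\Om|\eps(u)|^2\,dx}{\int_\Om|u|^2\,dx}:\ u\in H^1(\Om;\R^3)\setminus\{0\},\ \dv u=0,\ u\perp\mathcal R\right\},
\end{equation}
which is the first nonzero eigenvalue of the Stokes operator with traction-free boundary. Clearly, $\La(\Om)\le\mu\La^\infty(\Om)$.

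We ask which body of given volume has the largest $\La(\Om)$. Let us recall what is known about the neighboring problems, where $B$ always denotes a ball with $|B|=|\Om|$.
\begin{enumerate}[wide=12pt,itemsep=5pt]
\item For the free membrane, $B$ maximizes the first nonzero eigenvalue. This is due to \textsc{Szeg\H{o}} \cite{Sz} for simply connected planar domains and to \textsc{Weinberger} \cite{We} in general, and a quantitative version was obtained by \textsc{Brasco \& Pratelli} \cite{BP}. Weinberger's method has since been adapted to the next Neumann eigenvalue by \textsc{Bucur \& Henrot} \cite{BH}, to the Robin problem by \textsc{Freitas \& Laugesen} \cite{FL}, and to weighted Neumann and Steklov problems by \textsc{Vinokurov} \cite{Vi}. The conclusion is not universal: \textsc{Bobkov \& Parini} \cite{BoP} showed that it fails for the fractional Neumann Laplacian.
\item For eigenvalues whose eigenfunctions have higher angular degree, and for domains with holes, inequalities of this type were derived under symmetry assumptions on $\Om$ by \textsc{Ashbaugh \& Benguria} \cite{AB} and by \textsc{Anoop, Bobkov, \& Dr\'abek} \cite{ABD}. The symmetry supplies the orthogonality of trial functions.
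\item For the free plate under positive tension, the maximality of $B$ was proved by \textsc{Chasman} \cite{Ch1}, see also \cite{Ch2}. In that problem the kernel consists of constants. Without tension the kernel is larger, and the maximality of $B$ was suggested, but not proved, by \textsc{Buoso \& Provenzano} \cite[Section~6]{BuP}.
\item For elastic bodies and viscous fluids with \textit{clamped} boundary, the analogue of the Faber-Krahn inequality is false in general. \textsc{Henrot, Lemenant, \& Privat} \cite{HLP} showed that the disk does not minimize the first Lam\'e eigenvalue for a range of Poisson ratios, and \textsc{Henrot, Mazari-Fouquer, \& Privat} \cite{HMP} showed that the ball in $\R^3$ does not minimize the first Stokes eigenvalue.
\end{enumerate}

The free vibrations of the ball were computed by \textsc{Lamb} \cite{La} in 1882. However, we are not aware of any earlier sharp upper bound for $\La(\Om)$ in terms of the volume, even for convex or symmetric bodies. Our first result shows that, in contrast to the clamped case, the ball is optimal for every material.

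\begin{theorem}[Szeg\H{o}-Weinberger inequality for the Lam\'e system]\label{thm1}
Let \ref{ass} hold, let $\Om\subset\R^3$ be a bounded connected Lipschitz domain, and let $|B_R|=|\Om|$. Then
\begin{equation}\label{eq:main}
\La(\Om)\le\La(B_R).
\end{equation}
Equality holds in \eqref{eq:main} if and only if $\Om$ is a ball.
\end{theorem}

Let $j_l$ be the spherical Bessel functions, and let $\La_*\approx 6.256$ be the square of the first positive root of $kj_2'(k)=j_2(k)$. We will see that $\La^\infty(B_R)=\La_*R^{-2}$, and that $\La(B_R)=\mu\La_*R^{-2}$ whenever $\lambda\ge0$. The main part of Theorem~\ref{thm1} is contained in our second result, which involves the Fraenkel asymmetry $\mathcal A(\Om)=\min_{x_0}|\Om\,\triangle\,(x_0+B_R)|/|\Om|$.

\begin{theorem}[Quantitative inequality for the Stokes operator]\label{thm2}
Let $\Om\subset\R^3$ be a bounded connected Lipschitz domain, and let $|B_R|=|\Om|$. Then
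\begin{equation}\label{eq:quant}
\La^\infty(\Om)\le\La^\infty(B_R)\big(1-10^{-4}\mathcal A(\Om)^2\big).
\end{equation}
Consequently, the same inequality holds for $\La$ in place of $\La^\infty$ if $\nu\in[0,\frac12)$.
\end{theorem}

The choice $\lambda=0$ in Theorem~\ref{thm1} identifies the domain with the best Korn-Poincar\'e inequality.

\begin{corollary}
Let $\Om$ and $R$ be as above, and let $C(\Om)$ be the least constant such that
$$
\min_{v\in\mathcal R}\int_\Om|u-v|^2\,dx\le C(\Om)\int_\Om|\eps(u)|^2\,dx\quad\text{for all } u\in H^1(\Om;\R^3).
$$
Then $C(\Om)\ge 2R^2/\La_*$, with equality if and only if $\Om$ is a ball.
\end{corollary}

Our starting point is the version of Weinberger's method developed in \cite[Lemma~2.1 and Proposition~2.2]{ABD}. There, the radial profile of a mode of arbitrary angular degree is continued beyond the outer sphere, the Lagrangian of the continued mode is compared pointwise with its value on that sphere, and the mass of $\Om$ is then transplanted. For $\nu\ge0$, the fundamental modes of the elastic ball are five torsional fields of angular degree two, whose profile solves the same radial equation as in \cite{ABD}. We continue this profile linearly, as is done for plates in \cite{Ch1}.

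The difficulty is orthogonality. Five fields have to be orthogonal to six rigid motions, while the choice of the origin gives only three parameters. Unlike \cite{AB,ABD}, we do not impose symmetry to resolve this. We subtract the projections onto $\mathcal R$ and estimate the loss, using three observations. First, linear fields provide a priori bounds on the second moments of any competitor of the ball. Second, if a suitable linear field is added to each torsional field, then the main part of the loss due to rotations cancels. Third, the loss due to translations is a quadrupole moment of $\Om$, and it is dominated by the gain from mass transplantation, see Proposition~\ref{prop:key}.

The paper is organized as follows. Section~\ref{sec:ball} describes the spectrum of the ball and the trial fields, and contains the key Proposition~\ref{prop:key}. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:final} lists some remarks and open questions. Estimates for Bessel functions are collected in Appendix~\ref{sec:appA}, and algebraic identities in Appendix~\ref{sec:appB}. No computer calculations are used in the proofs.

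\section{Spectrum of the ball}\label{sec:ball}

By homogeneity and scaling, we assume from now on that
$$
\mu=1,\qquad |\Om|=|B_1|,
$$
and we put $\gamma=1/(\lambda+2)\in(0,\frac34)$. Let $\mathcal S$ be the space of symmetric traceless $3\times3$ matrices with the inner product $M:S=\tr(MS)$, and fix an orthonormal basis $M_1,\dots,M_5$ of $\mathcal S$.

Two families of eigenfunctions of \eqref{eq:EP} in $B_1$ are relevant, see \cite{La} or \cite[Chapter~XII]{Lo}. The \textit{torsional} modes $j_2(\sqrt{\La_*}\,r)\,\om\times M\om$, $M\in\mathcal S$, are divergence-free and have the eigenvalue $\La_*$ for every $\lambda$. The lowest \textit{radial} mode has an eigenvalue $z_0=z_0(\lambda)$ and the form $V(r)\om$, where
\begin{equation}\label{eq:V}
V(r)=\frac{j_1(\sqrt{\gamma z_0}\,r)}{j_1(\sqrt{\gamma z_0})},\qquad V'(1)=-\frac{2\lambda}{\lambda+2}.
\end{equation}
Which modes are the lowest is well known from numerical tables. Since we need a proof for all $\lambda$, we give one in Appendix~\ref{sec:appA}.

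\begin{lemma}\label{lem:ball}
We have $6.253<\La_*<6.26$ and $\La(B_1)=\min\{\La_*,z_0\}$. If $z_0\le\La_*$, then $V'>0$ in $(0,1]$, and hence $\lambda<0$. In particular, $\La(B_1)=\La_*$ for $\lambda\ge0$, and $\La^\infty(B_1)=\La_*$.
\end{lemma}

Let us continue the torsional profile to a $C^1$-function by setting
\begin{equation}\label{eq:G}
G(r)=\left\{
\begin{aligned}
&j_2(\sqrt{\La_*}\,r)/j_2(\sqrt{\La_*}) &&\text{for } 0\le r\le1,\\
&r &&\text{for } r\ge1.
\end{aligned}\right.
\end{equation}
Our trial fields are
$$
u_i(x)=G(r)\,\om\times M_i\om,\qquad i=1,\dots,5.
$$
They are of class $C^1$ and divergence-free in $\R^3$. We will use the constant $\theta=2/\La_*<0.32$ and the following functions of $r$:
\begin{gather*}
q=\frac Gr,\qquad H=2q-G',\qquad e=(q-H)^2+4q^2,\qquad f=\frac\theta2\,e-G^2+1-2\theta,\\
\phi=|f|-\frac{\frac25r^2(G-1)^2+\frac1{16}(rG-H)^2}{|r^2-1|}.
\end{gather*}
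Note that $q=H=1$ for $r\ge1$. The function $f$ is, up to a factor, the difference between the Lagrangian of the trial fields and its value at $r=1$. The function $\phi$ is what remains of $|f|$ after the loss due to rotations is taken into account. The next lemma, proved in Appendix~\ref{sec:appA}, takes the place of \cite[Lemma~2.1]{ABD}.

\begin{lemma}\label{lem:G}
The following assertions hold:
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{G1} $0<q\le1$, $e\le5$, and $|G-r^2|\le|r^2-1|$ for all $r>0$.
\item\label{G2} $f>0$ in $(0,1)$, $f=1-r^2$ in $[1,+\infty)$, and $\int_{B_1}(G^2-\frac\theta2e)\,dx=0$.
\item\label{G3} $\phi\ge\frac56q\,(1-r^2)$ in $(0,1)$, and $\phi\ge\frac53(r-1)+\frac12(r-1)^2$ in $(1,+\infty)$.
\end{enumerate}
\end{lemma}

We denote by $\av{\cdot}$ the mean value over $\Om$ and by a bar the mean value over the unit sphere. We also introduce the signed measure
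$$
dw=|B_1|^{-1}(\mathbf 1_\Om-\mathbf 1_{B_1})\,dx.
$$
It has zero total mass, and it is nonnegative outside $B_1$ and nonpositive inside. For $l\ge1$, let $\mathcal P_l$ be the set of real spherical harmonics $p$ of degree $l$ with $\overline{p^2}=1/(2l+1)$. For a function $\chi=\chi(r)$, define
$$
A_l[\chi]=\max_{p\in\mathcal P_l}\av{\chi(r)p(\om)}.
$$
This is a seminorm in $\chi$. By the addition theorem, $|p|\le1$ for $p\in\mathcal P_l$, and
\begin{equation}\label{eq:Al}
A_l[\chi]^2=\frac1{|\Om|^2}\int_\Om\int_\Om\chi(r)\chi(r')P_l(\om\cdot\om')\,dx\,dx',
\end{equation}
where $P_l$ is the Legendre polynomial. Since $\int_{B_1}\chi p\,dx=0$, we also have
\begin{equation}\label{eq:Albound}
\av{\chi p}=\int\chi p\,dw,\qquad A_l[\chi]\le\int|\chi|\,d|w|.
\end{equation}

The following identities are verified in Appendix~\ref{sec:appB}.

\begin{lemma}\label{lem:sums}
We have $\sum_i|u_i|^2=G^2$ and $2\sum_i|\eps(u_i)|^2=e$ pointwise. Moreover,
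\begin{equation}\label{eq:proj}
\sum_i|\av{u_i}|^2=A_2[G]^2,\qquad \sum_i|\av{x\times u_i}|^2=\frac35A_1[rG]^2+\frac25A_3[rG]^2,
\end{equation}
and, for any $\vartheta>0$,
\begin{equation}\label{eq:cross}
\sum_{i,j}\av{\vartheta\,\eps(u_i):M_j-u_i\cdot M_jx}^2\ge\frac25A_3[rG+\vartheta H]^2.
\end{equation}
Finally, every $p\in\mathcal P_2$ has the form $p=\om\cdot P\om$ with $P\in\mathcal S$, $|P|^2=\frac32$, and satisfies
\begin{equation}\label{eq:moments}
\overline{p^2}=\frac15,\qquad \overline{p^3}\le\frac2{35},\qquad\overline{p^4}=\frac3{35}.
\end{equation}
\end{lemma}

We can now state the key estimate. It says that the gain from mass transplantation exceeds the loss due to translations, provided that the latter is not too large.

\begin{proposition}\label{prop:key}
If $A_2[G]\le0.36$, then
\begin{equation}\label{eq:key}
\int\phi\,d|w|\ge\frac{145}{144}A_2[G]^2.
\end{equation}
\end{proposition}
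\begin{proof}
Put $\alpha=A_2[G]$, choose $p\in\mathcal P_2$ with $\alpha=\int Gp\,dw$, and set $t=\frac56\alpha\le0.3$. Since $\phi\ge0$, integration along rays gives
\begin{equation}\label{eq:legendre}
2t\alpha-\int\phi\,d|w|\le\overline{h(tp)},\qquad
h(a)=\left\{
\begin{aligned}
&3\int_1^\infty(2ar-\phi)_+\,r^2\,dr &&\text{for } a\ge0,\\
&3\int_0^1(2|a|G-\phi)_+\,r^2\,dr &&\text{for } a<0.
\end{aligned}\right.
\end{equation}
We claim that
\begin{equation}\label{eq:hbound}
h(a)\le3.64a^2+6.72a^3+12.7a^4\quad\text{for } |a|\le0.3.
\end{equation}

Let $a>0$. By Lemma~\ref{lem:G}~\ref{G3}, $h\le h_+$, where $h_+$ is defined as $h$ with $\phi$ replaced by $\phi_+=\frac53(r-1)+\frac12(r-1)^2$. The concave function $2ar-\phi_+$ is positive on an interval $(1,R_+)$ and negative beyond it, and $h_+'(a)=\frac32(R_+^4-1)$. At $r=1+1.2a(1+a)$ we have $\phi_+-2ar=0.08a^2(2-3a)^2\ge0$, so $R_+\le1+1.2a(1+a)$. Hence
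\begin{align*}
h(a)&\le\frac32\int_0^a\big((1+1.2s(1+s))^4-1\big)\,ds\\
&\le3.6a^2+6.72a^3+a^4\big(9.072+9.44a+7.26a^2+4.15a^3+1.56a^4+0.35a^5\big).
\end{align*}
The last bracket is less than $12.7$ for $a\le0.3$.

Let $a<0$. Since $G=qr$ and $q\le1$, Lemma~\ref{lem:G}~\ref{G3} yields
$$
h(a)\le h_-(|a|):=3\int_0^1\big(2|a|r-\tfrac56(1-r^2)\big)_+r^2\,dr.
$$
Here $h_-'=\frac32(1-R_-^4)$ with $R_-=\sqrt{1+b^2}-b$ and $b=1.2|a|$, and
$$
1-R_-^4=(4b+8b^3)\sqrt{1+b^2}-8b^2-8b^4\le4b-8b^2+10b^3.
$$
Integrating, we get $h(a)\le3.6a^2-5.76|a|^3+6.48a^4$. The right-hand side of \eqref{eq:hbound} exceeds this bound by $a^2(0.04-0.96|a|+6.22a^2)$, which is positive since the discriminant is negative. Thus \eqref{eq:hbound} holds.

It follows from \eqref{eq:hbound}, \eqref{eq:moments}, and $t\le0.3$ that
$$
\overline{h(tp)}\le t^2\left(\frac{3.64}5+6.72\cdot\frac{2}{35}\cdot0.3+12.7\cdot\frac3{35}\cdot0.09\right)\le0.95\,t^2.
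$$
Therefore, \eqref{eq:legendre} gives $\int\phi\,d|w|\ge2t\alpha-0.95t^2=\frac{145}{144}\alpha^2$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm2}}
If $\mathcal A(\Om)=0$, then the Lipschitz domain $\Om$ is a ball and there is nothing to prove. If $\La^\infty(\Om)<6.25$, then \eqref{eq:quant} follows from $\La_*>6.253$ and $\mathcal A(\Om)\le2$. We therefore assume that $\mathcal A(\Om)>0$ and $\La^\infty(\Om)\ge6.25$, and we set
$$
\vartheta=\frac{2}{\min\{\La^\infty(\Om),\La_*\}}\in[\theta,0.32].
$$
Rigid motions are divergence-free and have zero strain. Hence, \eqref{eq:Lainf} implies that
\begin{equation}\label{eq:KP}
\min_{v\in\mathcal R}\av{|u-v|^2}\le\vartheta\av{|\eps(u)|^2}\quad\text{whenever } u\in H^1(\Om;\R^3),\ \dv u=0.
\end{equation}
We place the origin at the center of mass of $\Om$ and choose the axes so that
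$$
\av{x}=0,\qquad \av{x\otimes x}=\operatorname{diag}(\sigma_1,\sigma_2,\sigma_3),\qquad\sigma_1\ge\sigma_2\ge\sigma_3>0.
$$
We also put
$$
\tau=\frac1{\sigma_2}+\frac1{\sigma_3},\qquad D=\av{r^2}-\frac35=\int|r^2-1|\,d|w|.
$$
The argument consists of five steps.

\textbf{Step 1. A priori bounds on the second moments.}
We claim that
\begin{equation}\label{eq:tau}
\tau\le\frac{65}4\quad\text{and}\quad D\tau\le2.65.
\end{equation}
If $S=\operatorname{diag}(s_1,s_2,s_3)$ is traceless, then the field $Sx$ is divergence-free and orthogonal to $\mathcal R$. So \eqref{eq:KP} gives
\begin{equation}\label{eq:lin}
\sum_is_i^2\sigma_i\le0.32\sum_is_i^2\quad\text{whenever } s_1+s_2+s_3=0.
\end{equation}
In particular, $\sigma_1+\sigma_2\le0.64$. On the other hand, $\sigma_1\sigma_2\sigma_3\ge5^{-3}$. Indeed, a volume-preserving linear map makes all three moments equal without changing their product, and the mean of $r^2$ over any set of volume $|B_1|$ is at least $\frac35$.

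Write $\sigma_2=y/5$. Then $1\le125\sigma_1\sigma_2^2\le y^2(3.2-y)$, which forces $y>0.6$. Moreover, $1/\sigma_3\le125\sigma_1\sigma_2\le16y-5y^2$. Consequently,
$$
y\left(\frac{65}4-\tau\right)\ge5y^3-16y^2+16.25y-5=5(y-1.3)^2(y-0.6)+0.07>0.
$$
Finally, $D=\sigma_1+\sigma_2+\sigma_3-0.6\le\sigma_3+0.04$ and $\sigma_3\tau\le2$, so that $D\tau\le2+0.04\cdot\frac{65}4=2.65$.

\textbf{Step 2. A priori bound on the quadrupole moment.}
Let us show that
\begin{equation}\label{eq:alpha}
A_2[G]\le0.36.
\end{equation}
We can write $\sigma_i=\bar\sigma+\varrho\cos(\psi+2\pi i/3)$ with $\bar\sigma=\frac13\av{r^2}$, $\varrho\ge0$, and $\psi\in\R$. Taking $s_i=\cos(\psi/2-2\pi i/3)$ in \eqref{eq:lin}, we obtain $\bar\sigma+\varrho/2\le0.32$. The traceless part of $\av{x\otimes x}$ has the norm $\varrho\sqrt{3/2}$. Thus, for $p=\om\cdot P\om\in\mathcal P_2$ we have $\av{r^2p}\le\frac32\varrho$, and
$$
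\int\big(r^2-1+r^2p\big)\,dw=\av{r^2}+\av{r^2p}-\frac35\le3\bar\sigma+\frac32\varrho-\frac35\le0.36.
$$
By Lemma~\ref{lem:G}~\ref{G1} and $|p|\le1$, the function $r^2-1+(r^2-G)p$ is nonnegative outside $B_1$ and nonpositive inside. Its integral with respect to $w$ is therefore nonnegative. Subtracting it, we get $\int Gp\,dw\le0.36$, which is \eqref{eq:alpha}.

\textbf{Step 3. Corrected trial fields.}
Fix $i$ and $S\in\mathcal S$. We apply \eqref{eq:KP} to $u=u_i+Sx$. Since $\av x=0$, for any $\kappa\in\R^3$ we have
\begin{align*}
\min_{t\in\R^3}\av{|u+\kappa\times x+t|^2}
&=\av{|u_i|^2}-|\av{u_i}|^2+2\av{u_i\cdot Sx}\\
&\quad+2\kappa\cdot\av{x\times u_i}+\av{|Sx+\kappa\times x|^2}.
\end{align*}
Let $K$ be the skew-symmetric matrix with $Kx=\kappa\times x$. By the Cauchy-Schwarz inequality,
$$
\av{|Sx+Kx|^2}\ge\sum_{j<k}\big((S_{jk}+K_{jk})^2\sigma_k+(S_{jk}-K_{jk})^2\sigma_j\big)\ge\sum_{j<k}\frac{4K_{jk}^2}{\sigma_j^{-1}+\sigma_k^{-1}}\ge\frac4\tau|\kappa|^2.
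$$
Minimizing in $\kappa$, we deduce from \eqref{eq:KP} that
$$
\av{|u_i|^2-\vartheta|\eps(u_i)|^2}\le|\av{u_i}|^2+\frac\tau4|\av{x\times u_i}|^2+2\av{\vartheta\,\eps(u_i):S-u_i\cdot Sx}+\vartheta|S|^2.
$$
The matrix $S$ is at our disposal. For its best choice, the sum of the last two terms equals $-\vartheta^{-1}\sum_j\av{\vartheta\,\eps(u_i):M_j-u_i\cdot M_jx}^2$. We sum over $i$ and use Lemma~\ref{lem:sums} to get
\begin{equation}\label{eq:sum}
\av{G^2-\frac\vartheta2e}\le A_2[G]^2+\frac{3\tau}{20}A_1[rG]^2+\frac25\left(\frac\tau4A_3[rG]^2-\frac1\vartheta A_3[rG+\vartheta H]^2\right).
\end{equation}

\textbf{Step 4. The loss due to rotations.}
Denote $X=A_3[rG+\vartheta H]$ and $Y=A_3[rG-H]$. The triangle inequality gives $(1+\vartheta)A_3[rG]\le X+\vartheta Y$. Since $\vartheta\le0.32$, \eqref{eq:tau} implies that
$$
\delta:=\frac{\tau\vartheta}{4(1+\vartheta)^2}\le\frac{65}{16}\cdot\frac{0.32}{1.32^2}<\frac34.
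$$
Hence the bracket in \eqref{eq:sum} is at most
$$
\frac{\delta(X+\vartheta Y)^2-X^2}{\vartheta}\le\frac{\delta\vartheta}{1-\delta}Y^2\le\frac{\tau\vartheta^2}{(1+\vartheta)^2}Y^2\le\left(\frac8{33}\right)^2\tau Y^2.
$$
Next, $A_1[r]=0$ by the choice of the origin, and so $A_1[rG]=A_1[r(G-1)]$. From \eqref{eq:Albound} and the Cauchy-Schwarz inequality we obtain
$$
A_1[rG]^2\le D\int\frac{r^2(G-1)^2}{|r^2-1|}\,d|w|,\qquad Y^2\le D\int\frac{(rG-H)^2}{|r^2-1|}\,d|w|.
$$
Observe that $\frac3{20}\cdot2.65<\frac25$ and $\frac25(\frac8{33})^2\cdot2.65<\frac1{16}$. In view of \eqref{eq:tau} and the definition of $\phi$, the inequality \eqref{eq:sum} becomes
\begin{equation}\label{eq:sum2}
\av{G^2-\frac\vartheta2e}\le A_2[G]^2+\int(|f|-\phi)\,d|w|.
\end{equation}

\textbf{Step 5. Mass transplantation.}
By Lemma~\ref{lem:G}~\ref{G2} and $\int dw=0$,
$$
\av{G^2-\frac\theta2e}=-\int f\,dw=\int|f|\,d|w|.
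$$
Since $e\le5$, it follows from \eqref{eq:sum2} that
$$
\int\phi\,d|w|\le A_2[G]^2+\frac52(\vartheta-\theta).
$$
Thanks to \eqref{eq:alpha}, Proposition~\ref{prop:key} applies, and we conclude that
\begin{equation}\label{eq:final}
\int\phi\,d|w|\le\frac{725}2(\vartheta-\theta).
\end{equation}

Let $m=|\Om\setminus B_1|/|B_1|$, so that $\mathcal A(\Om)/2\le m\le1$. Among subsets of $\R^3\setminus B_1$ of given volume, the integral of $r-1$ is least for a shell adjacent to $B_1$. Thus, Lemma~\ref{lem:G}~\ref{G3} gives
$$
\int\phi\,d|w|\ge\frac53\int_0^m\big((1+s)^{1/3}-1\big)\,ds\ge\frac53\int_0^m\frac s4\,ds\ge\frac5{96}\mathcal A(\Om)^2.
$$
Together with \eqref{eq:final}, this yields $\vartheta-\theta\ge\mathcal A(\Om)^2/6960>0$. In particular, $\vartheta=2/\La^\infty(\Om)$, and
$$
\frac{\La^\infty(\Om)}{\La_*}=1-\frac{\vartheta-\theta}{\vartheta}\le1-\frac{\mathcal A(\Om)^2}{6960}.
$$
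This proves \eqref{eq:quant}. The last assertion of the theorem follows from $\La(\Om)\le\La^\infty(\Om)$ and Lemma~\ref{lem:ball}.
\qed

\subsection{Proof of Theorem~\ref{thm1}}
If $\La_*\le z_0$, then Theorem~\ref{thm2} and Lemma~\ref{lem:ball} give
$$
\La(\Om)\le\La^\infty(\Om)\le\La_*=\La(B_1),
$$
and the second inequality is strict unless $\Om$ is a ball.

Assume now that $z_0<\La_*$, so that $\La(B_1)=z_0$. In this case, orthogonality can be achieved exactly, and the argument of \cite{We} and \cite[Proposition~2.2]{ABD} applies. By Lemma~\ref{lem:ball} and \eqref{eq:V}, $s:=-2\lambda/(\lambda+2)>0$. We continue $V$ by $V(r)=r^s$ for $r\ge1$ and obtain an increasing $C^1$-function. The function $a\mapsto\int_\Om\int_0^{|x-a|}V(t)\,dt\,dx$ tends to infinity as $|a|\to\infty$, and we place the origin at its minimum point. Then $u=V(r)\om$ is orthogonal to constant fields. It is also pointwise orthogonal to every field $\kappa\times x$. Thus, $u$ is admissible in \eqref{eq:La}.

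A direct calculation shows that
$$
F:=2|\eps(u)|^2+\lambda(\dv u)^2-z_0|u|^2=(\lambda+2)\left(V'-\frac{sV}r\right)^2+\left(\frac c{r^2}-z_0\right)V^2,
$$
where $c=4(3\lambda+2)/(\lambda+2)>0$. Since $\int_{B_1}F\,dx=0$, we have $c<z_0$. For $r>1$, the first term vanishes and $V>1$, so that $F<c-z_0$. For $r<1$, we have $F\ge c-z_0$. Indeed, this is evident if $c/r^2\ge z_0$, and otherwise it follows from $V^2\le1$. Therefore,
$$
\av F=\int F\,dw=\int\big(F-(c-z_0)\big)\,dw\le0,
$$
with strict inequality if $|\Om\setminus B_1|>0$. Hence $\La(\Om)\le z_0$, and equality is possible only if $\Om$ is a ball.
\qed

\section{Final comments and remarks}\label{sec:final}

\begin{enumerate}[label={\rm(\arabic*)}]
\item The two cases in the proof of Theorem~\ref{thm1} are separated by the Poisson ratio $\nu\approx-0.125$ at which $z_0=\La_*$. The quantitative inequality for $\La$ in Theorem~\ref{thm2} remains valid down to this value. We made no attempt to optimize the constant $10^{-4}$.
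\item There is no positive lower bound for $\La(\Om)$ or $\La^\infty(\Om)$ in terms of $|\Om|$. To see this, use the field $(2x_1,-x_2,-x_3)$ on a long thin cylinder directed along the $x_1$-axis.
\item The linear correction in Step~3 is what makes the proof work. For domains close to the ball, one has $\tau\approx10$, so the uncorrected loss contains a term close to $A_3[rG]^2$, which is of the same order as the gain. The correction replaces the weight $rG$ by a multiple of $rG-H$, which vanishes at $r=1$.
\item Our proof is three-dimensional. We do not know whether Theorem~\ref{thm1} holds in the plane or in dimensions four and higher.
\item The free plate without tension presents the same obstacle, namely, a kernel that is too large to be removed by the choice of the origin. It would be interesting to know whether the question from \cite[Section~6]{BuP} can be answered in a similar way.
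\end{enumerate}

\appendix
\section{}\label{sec:appA}

Here we prove Lemmas~\ref{lem:ball} and~\ref{lem:G}. For $l\ge0$ and $0<z<\pi^2$, we have $j_l(\sqrt z)>0$, and we put
$$
b_l(z)=\frac{\sqrt z\,j_{l+1}(\sqrt z)}{j_l(\sqrt z)}.
$$
The recurrence relations for Bessel functions give
\begin{equation}\label{eq:rec}
\frac{kj_l'(k)}{j_l(k)}=l-b_l(k^2),\qquad b_l(z)=\frac z{2l+3-b_{l+1}(z)}.
\end{equation}
Moreover, $b_l(z)/z=\sum_n2/(k_{l,n}^2-z)$, where $k_{l,n}$ are the positive zeros of $j_l$, and these zeros increase with $l$, see \cite[Chapter~XV]{Wa}. Hence, $b_l(z)/z$ increases in $z$ and decreases in $l$. The function $\mathcal J_l(z)=z^{-l/2}j_l(\sqrt z)$ satisfies $\mathcal J_l'=-\frac12\mathcal J_{l+1}$, so it is positive, decreasing, and convex in $[0,\pi^2)$.

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
By \eqref{eq:rec}, $\La_*$ is the solution of $b_2(z)=1$. The difference $1-b_2(z)$ has the sign of the alternating series
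$$
15\big(\mathcal J_2(z)-z\mathcal J_3(z)\big)=1-\frac{3z}{14}+\frac{5z^2}{504}-\frac{7z^3}{33264}+\frac{9z^4}{3459456}-\frac{11z^5}{518918400}+\cdots.
$$
At $z=6.253$, the sum of the first six terms is greater than $2\cdot10^{-4}$. At $z=6.26$, the sum of the first five terms is less than $-2\cdot10^{-4}$. Thus, $6.253<\La_*<6.26$. Since $b_3(\La_*)=7-\La_*$, the monotonicity of $b_l(z)/z$ yields
\begin{equation}\label{eq:b23}
b_2(z)\le\min\{1,0.16z\},\qquad b_l(z)\le0.12z\ \text{ for } l\ge3,\qquad 0<z\le\La_*.
\end{equation}

We recall the separation of variables from \cite{La}, \cite[Chapter~XII]{Lo}. Every eigenspace of \eqref{eq:EP} in $B_1$ with an eigenvalue $z>0$ is spanned by fields of the two forms
$$
j_l(\sqrt z\,r)\,\om\times\nabla_SY,\qquad c_1\nabla\big(j_l(\sqrt y\,r)Y\big)+c_2\nabla\times\nabla\times\big(j_l(\sqrt z\,r)Y\,x\big).
$$
Here $y=\gamma z$, $Y$ is a spherical harmonic of degree $l$, $\nabla_S$ is the gradient on the sphere, and only the term with $c_1$ is present for $l=0$. Let $z\le\La_*$, and write $a=b_l(y)$, $b=b_l(z)$.

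For the first form, the boundary condition reads $b=l-1$. By \eqref{eq:b23}, this holds only for $l=2$ and $z=\La_*$. The tractions of the two terms of the second form on $\partial B_1$ are nonzero multiples of
$$
\big(l(l-1)-\tfrac z2+2a\big)Y\om+(l-1-a)\nabla_SY,\qquad l(l+1)(l-1-b)Y\om+\big(l^2-1-\tfrac z2+b\big)\nabla_SY.
$$
For $l=0$, the boundary condition is $4b_0(\gamma z)=z$. The ratio $b_0(\gamma z)/z$ increases from $\gamma/3<\frac14$ to $+\infty$ as $\gamma z$ runs over $(0,\pi^2)$. Its unique point with the value $\frac14$ is $z_0$. For $l\ge1$, put $m=(l-1)(l+2)$ and $n=2l+3$. Then $z$ is an eigenvalue if and only if the determinant of the two tractions vanishes. This determinant equals
$$
\mathcal D=-\frac{(l-1)(2l+1)}2z+\frac{z^2}4+\big(m(l+1)-z\big)a+\left(ml-\frac z2\right)b-mab.
$$

It remains to show that $\mathcal D\ne0$ for $l\ge1$ and $0<z\le\min\{\La_*,z_0\}$. For such $z$, we have $z/4\ge b_0(y)\ge y/(3-y/5)$, and therefore
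\begin{equation}\label{eq:y}
y\le\frac{15z}{20+z}<3.6.
\end{equation}
Combining \eqref{eq:rec}, \eqref{eq:b23}, and \eqref{eq:y}, we get
\begin{equation}\label{eq:ab}
b_l(y)\le\frac{15z}{20n+(n-1.8)z},\qquad b_l(z)\le\frac z{n-0.12z}\qquad\text{for } l\ge2.
\end{equation}
In particular, $b_2(y)\le3z/(28+z)$. Note also that, for $l\ge2$ and $a,b\le1.01$, both derivatives $\partial_a\mathcal D=m(l+1-b)-z$ and $\partial_b\mathcal D=m(l-a)-z/2$ are positive. So we may replace $a$ and $b$ by upper bounds in this range.

\textit{The case $l=1$.} Here $\mathcal D=z(\frac z4-a-\frac b2)$. By \eqref{eq:rec}, $y=b_0(y)(3-a)=a(5-b_2(y))$. Hence,
$$
a=\frac{3b_0(y)}{5+b_0(y)-b_2(y)}\le\frac{3z}{4(5+\beta)},\quad\text{where }\ \beta=\frac z4-\frac{3z}{28+z},
$$
while $b\le z/(5-0.16z)$. Thus, $\mathcal D>0$ provided that $\beta(3-0.16z)>0.32z$. This condition is equivalent to $12.16-0.84z-0.16z^2>0$, which holds for $0<z\le6.26$.

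\textit{The case $l=2$.} Substituting $a=3z/(28+z)$ and $b=z/(7-0.12z)$, we obtain
$$
(28+z)(7-0.12z)\frac{\mathcal D}z\le-14-3.42z+1.07z^2-0.03z^3.
$$
The right-hand side is convex on $[0,6.26]$ and negative at both endpoints. So $\mathcal D<0$.

\textit{The case $l\ge3$.} Now $n\ge9$, and \eqref{eq:ab} implies that
$$
a\le\frac{3z}{4n}(1-0.03z),\qquad b\le\frac zn(1+0.015z).
$$
These two bounds are not less than $0.6z/n$ and $z/n$, respectively. Substituting them, we find that
$$
\frac{\mathcal D}z\le-\frac{l(l-1)^2}{4n}+z\left(\frac14-\frac{0.0075\,m(l+3)+1.1}n-\frac{0.6\,m}{n^2}\right).
$$
For $l=3$, the first term is $-\frac13$ and the bracket is less than $0.01$. For $l\ge4$, the first term is at most $-\frac9{11}$, and the bracket is less than $0.1$ because $m(l+3)/n>11$ and $m/n^2>\frac17$. So $\mathcal D<0$.

We have proved that $\La(B_1)=\min\{\La_*,z_0\}$. If $z_0\le\La_*$, then \eqref{eq:y} holds for $y=\gamma z_0$, and $b_1(y)\le y/4<1$. Hence, $rV'/V=1-b_1(yr^2)>0$ in $(0,1]$, and $\lambda<0$ by \eqref{eq:V}. Finally, for $\lambda=0$ we have $\La_*=\La(B_1)\le\La^\infty(B_1)$, and the reverse inequality holds since the torsional modes are divergence-free.
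\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
For $r\ge1$, we have $q=H=1$, $e=4$, and $f=1-r^2$, and the assertion~\ref{G1} is evident. Writing $y=r-1>0$, we get
$$
\phi=\frac{15}{16}(2y+y^2)-\frac25\,y\left(y+\frac1{2+y}\right)\ge1.675y+0.5375y^2\ge\frac53y+\frac12y^2.
$$

Let $0<r<1$ and $\xi=r^2$. We have $G=r^2g_2(\xi)$, where $g_l(\xi)=\mathcal J_l(\La_*\xi)/\mathcal J_l(\La_*)$. Both $g_2$ and $g_3$ are decreasing and convex, and they equal $1$ at $\xi=1$. Since $b_2(\La_*)=1$, we have $g_2'=-\frac12g_3$, which yields $H=r^3g_3$. Moreover,
$$
g_3(0)=\frac{\La_*}7g_2(0)\le g_2(0)\le\left(1-\frac{\La_*}{14}+\frac{\La_*^2}{504}-\frac{\La_*^3}{33264}\right)^{-1}\le1.61.
$$
By convexity,
\begin{equation}\label{eq:g}
g_2\ge\frac{3-\xi}2,\qquad 1\le g_2,\,g_3\le1+0.61(1-\xi).
\end{equation}
Next, $rq'=q-H=q\,(1-b_2(\La_*\xi))\in[0,q]$. So $q\le q(1)=1$, $e\le5$, and $r^2\le G\le r$. This proves~\ref{G1}.

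Using $1-2\theta\ge0.36$, we get $f\ge q^2(1-r^2)+0.36(1-q^2)$, that is,
$$
f-q(1-r^2)\ge(1-q)\big(0.36-q(0.64-r^2)\big).
$$
Since $q\le1.61r$ and $r(0.64-r^2)\le0.2$, we conclude that $f\ge q(1-r^2)>0$. The function $G$ satisfies $-(r^2G')'+6G=\La_*r^2G$ in $(0,1)$ and $G'(1)=G(1)$. Therefore,
$$
\int_0^1e\,r^2\,dr=\int_0^1\big(r^2(G')^2+6G^2\big)\,dr-G(1)^2=\La_*\int_0^1G^2r^2\,dr,
$$
which completes the proof of~\ref{G2}.

Finally, \eqref{eq:g} gives $q\ge r(3-\xi)/2$ and $0\le1-G\le(1-\xi)(2-\xi)/2$. Bounding the convex function $(2-\xi)^2/(3-\xi)$ by its chord on $[0,1]$, we obtain
$$
\frac{r^2(1-G)^2}{q(1-\xi)^2}\le\frac{r(2-\xi)^2}{2(3-\xi)}\le\frac r2\left(\frac43-\frac56r^2\right)\le\frac13.
$$
Also, $(rG-H)^2=r^6(g_2-g_3)^2\le0.38\,q(1-\xi)^2$, since $r^6\le q$. Hence,
$$
\phi\ge\left(1-\frac2{15}-\frac{0.38}{16}\right)q(1-r^2)\ge\frac56\,q(1-r^2).\qedhere
$$
\end{proof}

\section{}\label{sec:appB}

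\begin{proof}[Proof of Lemma~\ref{lem:sums}]
Since $\{M_i\}$ is an orthonormal basis of $\mathcal S$, for all $a,b,c,d\in\R^3$ we have
\begin{equation}\label{eq:compl}
\sum_i(a\cdot M_ib)(c\cdot M_id)=\frac{(a\cdot c)(b\cdot d)+(a\cdot d)(b\cdot c)}2-\frac{(a\cdot b)(c\cdot d)}3.
\end{equation}
Let $\om,\om'$ be unit vectors and $t=\om\cdot\om'$. It follows from \eqref{eq:compl} that
\begin{gather*}
\sum_iM_i\om\cdot M_i\om'=\frac53t,\qquad\sum_i(\om\cdot M_i\om')^2=\frac12+\frac{t^2}6,\\
\sum_i(\om\cdot M_i\om)(\om\cdot M_i\om')=\frac23t,\qquad\sum_i(\om\cdot M_i\om)(\om'\cdot M_i\om')=t^2-\frac13.
\end{gather*}
Put $v_i=\om\times M_i\om$ and $n_i=\om\times v_i=(\om\cdot M_i\om)\om-M_i\om$. The above formulas yield
$$
\sum_iv_i(\om)\cdot v_i(\om')=P_2(t),\qquad\sum_in_i(\om)\cdot n_i(\om')=t^3=\frac35P_1(t)+\frac25P_3(t).
$$
Since $u_i=Gv_i$ and $x\times u_i=rGn_i$, we get $\sum_i|u_i|^2=G^2$, and \eqref{eq:proj} follows from \eqref{eq:Al}.

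Let $T_{ij}(x)=\det(x,M_ix,M_jx)$, and define $c_{ij}\in\R^3$ by $(c_{ij})_k=\sum_{l,m}\epsilon_{klm}(M_iM_j)_{lm}$, where $\epsilon_{klm}$ is the Levi-Civita symbol. Differentiating $u_i=r^{-2}G\,x\times M_ix$, we find that
\begin{equation}\label{eq:strain}
\eps(u_i):M_j=-H\,T_{ij}(\om)+q\,\om\cdot c_{ij},\qquad u_i\cdot M_jx=rG\,T_{ij}(\om).
\end{equation}
Since $\Delta T_{ij}=2x\cdot c_{ij}$, the function $Z_{ij}(\om)=T_{ij}(\om)-\frac15\om\cdot c_{ij}$ is a spherical harmonic of degree three.

Sums over $i,j$ of products of these functions do not depend on the orthonormal basis of $\mathcal S$, and so they are invariant under simultaneous rotations of $\om$ and $\om'$. Comparing the degrees in $\om$ and $\om'$, we see that
\begin{gather*}
\sum_{i,j}Z_{ij}(\om)Z_{ij}(\om')=\gamma_3P_3(t),\qquad\sum_{i,j}Z_{ij}(\om)\,(\om'\cdot c_{ij})=0,\\
\sum_{i,j}(\om\cdot c_{ij})(\om'\cdot c_{ij})=\gamma_1P_1(t)
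\end{gather*}
for some constants $\gamma_1,\gamma_3$. If $M_i=\operatorname{diag}(m_1,m_2,m_3)$, then $\sum_j|c_{ij}|^2=\frac12\sum_{k<l}(m_k-m_l)^2=\frac32$. By rotation invariance, the same holds for every $M_i$. Thus, $\gamma_1=\frac13\cdot5\cdot\frac32=\frac52$. Further, $T_{ij}(\om)=v_i\cdot M_j\om$ and $v_i\perp\om$, so \eqref{eq:compl} gives $\sum_{i,j}T_{ij}(\om)^2=\frac12\sum_i|v_i|^2=\frac12$. Hence, $\gamma_3=\frac12-\frac{\gamma_1}{25}=\frac25$.

Since $\eps(u_i)\in\mathcal S$, we now obtain from \eqref{eq:strain} that
$$
2\sum_i|\eps(u_i)|^2=2\gamma_3H^2+2\gamma_1\left(q-\frac H5\right)^2=(q-H)^2+4q^2=e.
$$
In the same way, with $\chi=rG+\vartheta H$, we have
$$
\vartheta\,\eps(u_i):M_j-u_i\cdot M_jx=-\chi Z_{ij}(\om)+\left(\vartheta q-\frac\chi5\right)\om\cdot c_{ij}.
$$
By \eqref{eq:Al}, the left-hand side of \eqref{eq:cross} equals $\frac25A_3[\chi]^2+\frac52A_1[\vartheta q-\chi/5]^2$, and \eqref{eq:cross} follows.

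Finally, for $p=\om\cdot P\om$ with $P\in\mathcal S$, the standard formulas for moments on the sphere give
$$
\overline{p^2}=\frac{2\tr P^2}{15},\qquad\overline{p^3}=\frac{8\tr P^3}{105},\qquad\overline{p^4}=\frac{12(\tr P^2)^2+48\tr P^4}{945}.
$$
If $p\in\mathcal P_2$, then $\tr P^2=\frac32$, and the eigenvalues of $P$ are $\cos(\psi+2\pi k/3)$, $k=1,2,3$, for some $\psi$. Hence, $\tr P^3=\frac34\cos3\psi$ and $\tr P^4=\frac98$, which proves \eqref{eq:moments}.
\end{proof}

\end{document}
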